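\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,enumitem,microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{conjecture}{Conjecture}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\diam}{\mathsf{diam}}
\newcommand{\tw}{\mathsf{tw}}

\title{The Coarse Grid Theorem Holds up to a Logarithmic Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The coarse grid conjecture of Georgakopoulos and Papasoglu asserted that graphs excluding a planar graph as a \emph{fat minor} are quasi-isometric to graphs of bounded treewidth. It was refuted by Albrechtsen and Davies. We determine by how much it fails. For every planar graph $H$ there is a constant $k$ such that every $n$-vertex graph with no $d$-fat $H$ minor has a tree decomposition in which each bag is covered by $k$ balls of radius $kd\lceil\log n\rceil$, and the dependence on $n$ is optimal. The logarithm is caused by exponential growth of balls: on every class of subexponential growth, the conjecture holds as originally stated. We also obtain two results for arbitrary $H$. The fat minor conjecture is true for doubling graphs, and at the cost of distortion $\Oh(d\log^2 n)$, excluding a $d$-fat minor reduces to excluding an induced minor.
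\end{abstract}

\section{Introduction}\label{sec:intro}

The Grid Minor Theorem of Robertson and Seymour~\cite{RS86} says that graphs excluding a planar minor have bounded treewidth. Most of the theory of graph minors rests on it. It is therefore a basic test for \emph{coarse graph theory}~\cite{GP25}, which seeks versions of that theory for graphs regarded as metric spaces.

In this setting, minors are replaced by fat minors. A \emph{$d$-fat model} of a graph $H$ in a graph $G$ is a family of nonempty connected sets $B_x\subseteq V(G)$, one for each $x\in V(H)\cup E(H)$, such that
\begin{itemize}
\item $B_u$ meets $B_e$ if the vertex $u$ is incident with the edge $e$; and
\item every other pair of sets in the family is at distance at least $d$ in $G$.
\end{itemize}
If such a model exists, $H$ is a \emph{$d$-fat minor} of $G$. Small sets are replaced by \emph{$(k,r)$-coverable} sets, that is, subsets of a union of $k$ balls of radius $r$. A tree decomposition is $(k,r)$-coverable if all its bags are. Finally, graphs are compared by quasi-isometries. We say that $G$ is \emph{$q$-quasi-isometric} to $G'$ if there is a map $\phi\colon V(G)\to V(G')$ such that
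\[\dist_G(u,v)/q-q\ \leq\ \dist_{G'}(\phi(u),\phi(v))\ \leq\ q\cdot\dist_G(u,v)+q\qquad\text{for all }u,v\in V(G),\]
and every vertex of $G'$ is within distance $q$ of the image. Having a $(k,r)$-coverable tree decomposition is equivalent, up to the parameters, to being quasi-isometric to a graph of bounded treewidth~\cite{Hick25,NSStw}.

The \emph{fat minor conjecture} of Georgakopoulos and Papasoglu~\cite{GP25} proposed that a graph with no $d$-fat $H$ minor is $q$-quasi-isometric to an $H$-minor-free graph, where $q$ depends only on $d$ and $H$. Their \emph{coarse grid conjecture} asked only, for planar $H$, for a quasi-isometry to a graph of bounded treewidth. Both are false. The first was refuted by Davies, Hickingbotham, Illingworth, and McCarty~\cite{DHIM24}, and fails already for $H=K_{2,2,2}$~\cite{ADG26}. The second was refuted by Albrechtsen and Davies~\cite{AD25}, building on a construction of Nguyen, Scott, and Seymour~\cite{NSSweak}.

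This leaves open how far from bounded treewidth a graph with no fat grid can be. There are complete answers for some particular excluded graphs, such as $K_4$~\cite{AJKW25} and $K_{2,t}$~\cite{ADG25}. Chudnovsky, Codsi, Ajaykrishnan, and Lokshtanov~\cite{CCAL26} constructed coarse tree decompositions under the stronger assumption that certain induced minors are excluded. For general $H$, Bonnet, Le, Pilipczuk, and Pilipczuk proved the following.

\begin{theorem}[\cite{BLPP26}]\label{thm:BLPP}
For every graph $H$ and $\varepsilon>0$, every $n$-vertex graph with no $d$-fat $H$ minor has an $(\Oh_H(n^{1/2+\varepsilon}),\Oh(d/\varepsilon))$-coverable balanced separator, with respect to any vertex weights.\footnote{Subscripts of $\Oh$ list the parameters on which the hidden constant may depend. Logarithms are binary, $d$ is a positive integer, and $n\geq2$.}
\end{theorem}

For non-planar $H$, grids show that polynomially many balls are needed, even if their radius is logarithmic. For planar $H$ this obstruction is absent.

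\paragraph*{Our results.}
Our main result is that the coarse grid conjecture becomes true once the radius is multiplied by $\log n$. The number of balls is then a constant.

\begin{theorem}\label{thm:main}
For every planar graph $H$ there is a constant $k$ such that the following holds. Let $G$ be an $n$-vertex graph with no $d$-fat $H$ minor, and let $r\coloneqq kd\lceil\log n\rceil$. Then $G$ has a $(k,r)$-coverable tree decomposition, and $G$ is $r$-quasi-isometric to a graph of treewidth less than $k$.
\end{theorem}

For any vertex weights, some bag of a tree decomposition is a balanced separator. Thus, for planar $H$ and logarithmic radius, the $\Oh_H(\sqrt n)$ balls supplied by Theorem~\ref{thm:BLPP} are reduced to $\Oh_H(1)$ balls. The radius cannot be improved, whatever constant number of balls is allowed.

\begin{theorem}\label{thm:lower}
For all integers $k,r\geq 1$ there is a graph on $2^{\Oh(k(r+\log k))}$ vertices that excludes the $64\times64$ grid as a $3$-fat minor and has no $(k,r)$-coverable tree decomposition.
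\end{theorem}

The construction behind Theorem~\ref{thm:lower} is a variant of those in~\cite{AD25,NSSweak}, and the credit for it belongs there. We give a full proof because we need to control the number of vertices.

We derive Theorem~\ref{thm:main} from a statement that depends only on the sizes of balls at a single scale.

\begin{theorem}\label{thm:growth}
For every planar graph $H$ there is a constant $k$ such that the following holds. Let $G$ have no $d$-fat $H$ minor, and let $r\geq kd$ be such that every ball of radius $r$ in $G$ has at most $2^{r/(kd)}$ vertices. Then $G$ has a $(k,r)$-coverable tree decomposition, and $G$ is $r$-quasi-isometric to a graph of treewidth less than $k$.
\end{theorem}

In particular, the coarse grid conjecture holds, with constant distortion, on every class of graphs whose balls of radius $r$ have $2^{o(r)}$ vertices.

Another consequence is a coarse Erd\H{o}s--P\'osa theorem. With radius independent of $n$, such a theorem holds for $H=K_3$~\cite{ABBD26} and fails for some planar graphs~\cite{AD25}.

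\begin{corollary}\label{cor:EP}
Let $H$ be a connected planar graph and $p\geq1$. Every $n$-vertex graph contains $p$ $d$-fat models of $H$ at pairwise distance at least $d$, or an $(\Oh_{H,p}(1),\Oh_{H,p}(d\log n))$-coverable set meeting every $d$-fat model of $H$.
\end{corollary}

Our two side results concern arbitrary excluded graphs. A graph is \emph{$\kappa$-doubling} if for every integer $r\geq1$, each of its balls of radius $2r$ is $(\kappa,r)$-coverable.

\begin{theorem}\label{thm:doubling}
For every $d$, every $\kappa$-doubling graph is $\Oh_\kappa(d)$-quasi-isometric to one of its own $d$-fat minors.
\end{theorem}

So the fat minor conjecture holds for doubling graphs and every family of excluded graphs. This includes its open Kuratowski case: a $\kappa$-doubling graph with no $d$-fat $K_5$ or $K_{3,3}$ minor is $\Oh_\kappa(d)$-quasi-isometric to a planar graph.

Davies et al.~\cite{DHIM24} showed that a quasi-isometry of constant distortion can reduce the fatness of an excluded minor to $3$, but not in general to $2$. Polylogarithmic distortion suffices for this step.

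\begin{theorem}\label{thm:thin}
For every $d$, every $n$-vertex graph $G$ is $\Oh(d\log^2n)$-quasi-isometric to a graph $G'$ such that every $2$-fat minor of $G'$ is a $d$-fat minor of $G$.
\end{theorem}

Hence, if $G$ has no $d$-fat $H$ minor, then $G'$ excludes as an induced minor the graph obtained by subdividing each edge of $H$ three times.

\paragraph*{Our techniques.}
Turning a minor into a fat minor requires dealing with paths that come close to each other, or to themselves. A shortcut removes such a conflict, but shortcuts come close to other shortcuts, and the process may go on for arbitrarily many rounds. The counterexamples exploit this with a binary tree of shortcuts. Our proof separates two aspects of the difficulty.

The first is a path coming close to itself. Call a path \emph{taut} if it has no short shortcut that saves more than a constant factor. In Lemma~\ref{lem:groups} we split an arbitrary set $X$ into groups, each joined to a center by taut paths, with the paths of different groups far apart. The paths are shortest for edge lengths that grow exponentially with the distance from $X$. Groups are merged by size, which keeps the paths within distance $\Oh(\log|X|)$ of $X$. This is the only source of the logarithm.

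The second is different paths coming close to each other. Lemma~\ref{lem:zip} shows that if taut paths can be colored with boundedly many colors so that paths of equal color are far apart, then all of them can be rerouted through one fat model while moving only a constant distance.

To combine the lemmas, we start from a partition into clusters, as in~\cite{BLPP26}. We take the one given by the theorem of Hickingbotham, Illingworth, Micek, and Walczak~\cite{HIMW26} on asymptotic dimension, and refine it into groups. If the intersection graph of the groups has large treewidth, then so does one of its subcubic subgraphs. (Passing to subcubic subgraphs is also central to Korhonen's induced grid theorem for bounded degree~\cite{Kor23}.) This subgraph needs only three taut paths from each group. Rerouting them gives a fat minor of large treewidth, to which the classical Grid Minor Theorem applies.

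\section{Preliminaries}\label{sec:prelims}

\paragraph*{Graphs.}
Graphs are finite and simple. The diameter of a vertex set is always measured in the whole graph. The power $G^d$ has vertex set $V(G)$, and two distinct vertices are adjacent in it if their distance in $G$ is at most $d$. Given a vertex coloring of $G$, an \emph{$s$-cluster} is a connected component of the subgraph of $G^s$ induced by one color class. Distinct $s$-clusters of the same color are at distance more than $s$.

In a tree decomposition, the nodes whose bags meet a given connected set form a subtree. We also use the standard fact that a family of subtrees of a tree has $p$ pairwise disjoint members or can be hit with $p-1$ nodes.

\begin{theorem}[\cite{RS86}]\label{thm:RS}
For every planar graph $H$, the graphs with no $H$ minor have treewidth $\Oh_H(1)$.
\end{theorem}

There are subcubic planar graphs of arbitrarily large treewidth, and a subcubic minor is present as a subdivision. So Theorem~\ref{thm:RS} bounds the treewidth of any graph by a function of the largest treewidth of its subcubic subgraphs.

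\paragraph*{Fat minors.}
A minor of a $d$-fat minor is again a $d$-fat minor: to contract an edge $uv$, use the set $B_u\cup B_{uv}\cup B_v$.

Let $\dot J$ be the graph obtained from $J$ by subdividing each edge once, so $V(\dot J)=V(J)\cup E(J)$. In a $3$-fat model of $J$, sets that meet or are joined by an edge have equal or adjacent indices in $\dot J$. Hence, for a walk inside the union of the model, the indices of the sets it meets induce a connected subgraph of $\dot J$.

\begin{theorem}[{\cite[Theorem~3]{DHIM24}}]\label{thm:power}
Every $3$-fat minor of $G^d$ is a $d$-fat minor of $G$.
\end{theorem}

Graphs excluding a planar fat minor have bounded asymptotic dimension~\cite{HIMW26}. We need only the following special case.

\begin{theorem}[\cite{HIMW26}]\label{thm:HIMW}
For every planar graph $H$ there is $c$ such that every graph with no $3$-fat $H$ minor has a $c$-coloring whose $1$-clusters have diameter at most $c$.
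\end{theorem}

\begin{lemma}\label{lem:coloring}
With $H$ and $c$ as above, for every integer $s\geq3$, every graph $G$ with no $3$-fat $H$ minor has a $c$-coloring whose $s$-clusters have diameter at most $cs$.
\end{lemma}
\begin{proof}
The graph $G$ has no $s$-fat $H$ minor. By Theorem~\ref{thm:power}, we may apply Theorem~\ref{thm:HIMW} to $G^s$.
\end{proof}

\paragraph*{Taut paths.}
A path $P$ in $G$ is \emph{$L$-taut} if
\[\dist_P(x,y)\leq4\cdot\dist_G(x,y)\qquad\text{for all }x,y\in V(P)\text{ with }\dist_G(x,y)\leq L.\]
Paths may consist of a single vertex. We write $P[x,y]$ for the subpath between $x$ and $y$. The vertices of an $L$-taut path that belong to a set of diameter $\Delta\leq L$ lie on a subpath of length at most $4\Delta$.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:growth}}\label{sec:main}

We begin with the lemma that produces taut paths.

\begin{lemma}\label{lem:groups}
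Let $L\geq1$ be an integer and $\alpha\coloneqq\log(4L+3)$. Every nonempty set $X$ of vertices of a graph $G$ can be partitioned into groups, with a center $z_A\in A$ for each group $A$ and an $L$-taut $z_A$--$a$ path $P_{A,a}$ for each $a\in A$, so that
\begin{enumerate}[label=(\arabic*)]
\item paths of different groups are at distance more than $L$; and
\item every vertex of every path is within distance $4L(1+\alpha\log|X|)$ of $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Discard the components of $G$ that miss $X$. Put
\[w(v)\coloneqq2^{\dist_G(v,X)/(4L)},\]
give each edge $uv$ the cost $\min(w(u),w(v))$, and let $\delta(x,y)$ be the least cost of an $x$--$y$ path. On any path starting at $x$, each of the first $4L$ edges has cost between $w(x)/2$ and $2w(x)$. In particular,
\begin{equation}\label{eq:link}
\delta(x,y)\leq2w(x)\cdot\dist_G(x,y)\qquad\text{whenever }\dist_G(x,y)\leq L.
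\end{equation}
On the other hand, for $j\leq L$, a path from $x$ with more than $4j$ edges costs more than $2jw(x)$. It follows that every cheapest path is $L$-taut.

We maintain a partition into groups, with centers, satisfying
\begin{equation}\label{eq:radius}
\delta(z_A,a)\leq|A|^\alpha\qquad\text{for all groups }A\text{ and all }a\in A,
\end{equation}
and we always let $P_{A,a}$ be a cheapest $z_A$--$a$ path. Initially all groups are singletons. Note that
\begin{equation}\label{eq:weight}
w(v)\leq2|A|^\alpha\qquad\text{for every vertex }v\text{ of }P_{A,a}.
\end{equation}
Indeed, $w(z_A)=1$, and for $v\neq z_A$ the edge preceding $v$ costs at least $w(v)/2$.

Suppose (1) fails. Then there are distinct groups $A,B$ with $|A|\geq|B|$, a vertex $u$ on a path of $A$, and a vertex $v$ on a path of $B$, such that $\dist_G(u,v)\leq L$. By \eqref{eq:link} and \eqref{eq:weight}, applied at $v$, we have $\delta(u,v)\leq4L|B|^\alpha$. So for every $b\in B$,
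\begin{align*}
\delta(z_A,b)&\leq\delta(z_A,u)+\delta(u,v)+\delta(v,z_B)+\delta(z_B,b)\\
&\leq|A|^\alpha+(4L+2)|B|^\alpha=|A|^\alpha+(2|B|)^\alpha-|B|^\alpha\leq(|A|+|B|)^\alpha,
\end{align*}
where the last step uses convexity and $|A|\geq|B|$. Therefore we may replace $A$ and $B$ by the group $A\cup B$ with center $z_A$, preserving \eqref{eq:radius}.

Each such step decreases the number of groups, so eventually (1) holds. Property (2) follows from \eqref{eq:weight}.
\end{proof}

The next lemma turns taut paths into a fat model.

\begin{lemma}\label{lem:zip}
For every $c\geq1$ there is $D$ such that the following holds for all $L\geq3D$. Let $\Pp$ be a family of $L$-taut paths in a graph $G$, colored with $c$ colors so that distinct members of the same color are at distance more than $L$. Then there are a graph $J$, a $3$-fat model of $J$ in $G$, and walks $W_P$ for $P\in\Pp$, such that
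\begin{enumerate}[label=(\arabic*)]
\item every set of the model has diameter at most $D$;
\item $W_P$ has the same ends as $P$ and lies in the union of the model; and
\item $W_P$ is at most $D$ times as long as $P$, and all its vertices are within distance $D$ of $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set
\[b_0\coloneqq2\cdot21^{c^2},\qquad b\coloneqq9cb_0,\qquad M\coloneqq220^{b+1},\qquad D\coloneqq\max\bigl(10c^2M,\,24^{c^2}\bigr).\]
We first reroute the paths so that they come close to each other only at a sparse set of places. Then we enclose those places in sets of the model.

\paragraph*{Rerouting.}
On each path of $\Pp$ we maintain a set of \emph{marks}, initially its ends. A \emph{segment} is a subpath between consecutive marks. Each segment is \emph{live} or \emph{dead}, and is initially live. When a new mark splits a segment, both parts inherit its status. We also maintain a set of \emph{links}, which are paths of length at most $2$ between marks. The walk $W_P$ will always be a concatenation of live segments and links. Initially $W_P=P$.

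We perform a round $(j,i)$ for each pair of colors $j>i$, in nonincreasing order of $j$. Round $(j,i)$ kills only segments of color $j$. Thus all segments of color $i$ are live during this round.

In round $(j,i)$, we treat each live segment $Q$ of color $j$ as follows. Call a vertex of $Q$ \emph{near} if it is within distance $2$ of a path of color $i$. List the near vertices in their order on $Q$, and break the list into \emph{runs} wherever two consecutive ones are more than $M$ apart on $Q$. For each run, mark its first vertex $x$ and its last vertex $y$.

Suppose $x\neq y$. Since $L\geq M+4$, all vertices of the run are near the same path $P'$ of color $i$. For each vertex $z$ of the run, choose $z'\in V(P')$ with $\dist_G(z,z')\leq2$. Mark $x'$ and $y'$ on $P'$, add an $x$--$x'$ link and a $y$--$y'$ link, and kill $Q[x,y]$. In all the walks, replace $Q[x,y]$ by the detour made of these two links and $P'[x',y']$.

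If consecutive vertices $z_1,z_2$ of the run are $g$ apart on $Q$, then $1\leq g\leq M$, and $P'[z_1',z_2']$ has length at most $4(g+4)$ by tautness. These subpaths cover $P'[x',y']$. Hence the detour is at most $24$ times as long as $Q[x,y]$, and stays within distance $4(M+4)+2\leq5M$ of it. There are fewer than $c^2$ rounds, so (3) holds at the end.

After round $(j,i)$, every near vertex of a live segment of color $j$ is a mark. So after the last round we have the following.
\begin{itemize}
\item[$(\ast)$] If two vertices on live segments of different members of $\Pp$ are at distance at most $2$, then one of them is a mark.
\end{itemize}

\begin{claim}\label{clm:sparse}
For every set of diameter at most $M$, the number of marks it contains plus the number of segments it meets is at most $b$.
\end{claim}
\begin{proof}
Suppose that before round $(j,i)$, every subpath of length at most $M$ of a member of $\Pp$ carries at most $a$ marks, where $a\geq2$. Let $R$ be such a subpath.

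If $R$ has color $j$, then it meets at most $a+1$ segments, and at most one run in each. So it carries at most $a+2(a+1)\leq4a$ marks after the round. If $R$ has color $i$, then its new marks come from marks of color $j$ that are pairwise within distance $M+4$. These lie on one path, and by tautness on a subpath of length at most $5M$, so there are at most $20a$ of them. In both cases $R$ ends the round with at most $21a$ marks.

We may start with $a=2$, so the final bound is $b_0$. A set of diameter at most $M$ meets at most $c$ paths, each within a subpath of length at most $4M$. Such a subpath carries at most $4b_0$ marks and meets at most $4b_0+1$ segments.
\end{proof}

\paragraph*{Enclosing the marks.}
We maintain a family of connected sets called \emph{cores}, initially the balls of radius $2$ around the marks. If a live segment $Q$ meets a core $K$, let $Q_K$ be the smallest subpath of $Q$ that contains all vertices of $Q$ within distance $10$ of $K$. Let $K^+$ be the union of $K$ and all these subpaths. It is connected. If $\diam(K)\leq M$, then by tautness $K^+$ lies within distance $4\,\diam(K)+90$ of $K$.

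Apply the following operations for as long as possible.
\begin{itemize}
\item If a live segment is at distance $1$ or $2$ from a core, add to the core a shortest path to this segment.
\item If $K_1,K_2$ are distinct cores with $\dist_G(K_1^+,K_2^+)\leq30$, replace them by the union of $K_1$, $K_2$, and a shortest path between them.
\end{itemize}
Define the \emph{size} of a core as the number of initial cores merged into it plus the number of live segments it meets. The output of an operation has larger size than each input.

We claim that every core has some size $\sigma\leq b$ and diameter at most $220^\sigma$. This is true initially. If the inputs of an operation have diameter at most $\Delta$, where $1\leq\Delta\leq220^b$, then the output has diameter at most
\[2\Delta+2(4\Delta+90)+30\leq220\Delta\leq M.\]
By Claim~\ref{clm:sparse} its size is again at most $b$, which completes the induction. In particular, the process stops. At that point the sets $K^+$ have diameter at most $10M$ and are pairwise more than $30$ apart. The cores contain all marks and links.

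\paragraph*{The model.}
Let $Q$ be a live segment. Its subpaths $Q_K$ are disjoint and contain both its ends. Consecutive ones are joined by a subpath of length more than $30$. Cut each such joining subpath into an odd number, at least three, of \emph{pieces} of length between $9$ and $27$, with consecutive pieces sharing an end.

The sets $K^+$ and the even-numbered pieces represent the vertices of $J$. Each odd-numbered piece represents an edge between the two sets containing its ends. The graph $J$ is simple, and (1) and (2) hold. It remains to check the distances from a piece $R\subseteq Q$ to the other sets.

Let $K$ be a core. If $Q$ meets $K$, then $\dist_G(R,K)\geq10$ by the definition of $Q_K$. Otherwise $\dist_G(R,K)\geq3$, because the first operation is not applicable. So $R$ is at distance at least $5$ from every mark, and at least $10$ from the ends of $Q$. By $(\ast)$, the first fact puts $R$ at distance at least $3$ from the live segments of all other paths. By tautness, the second puts it at distance at least $3$ from the other segments of its own path.

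Finally, $Q$ is a concatenation of pieces and subpaths $Q_K$. A subpath $Q_K$ lying between two pieces meets $K$ and has both ends at distance $10$ from $K$, so it has length at least $20$. Thus any two nonconsecutive parts of this concatenation are at least $9$ apart on $Q$, and by tautness at least $3$ apart in $G$. Consecutive parts belong to an incident vertex and edge of $J$. Hence the model is $3$-fat.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $c$ be the constant of Theorem~\ref{thm:HIMW} for $H$. Let $D$ be the constant of Lemma~\ref{lem:zip} for $3c$ colors, and put $L\coloneqq3D$ and $\alpha\coloneqq\log(4L+3)$. All of these depend only on $H$. We take $k$ sufficiently large in terms of $H$.

By Theorem~\ref{thm:power}, the graph $G^d$ has no $3$-fat $H$ minor. Until the end of Claim~\ref{clm:tw}, paths and distances refer to $G^d$. Let $s\coloneqq\lfloor r/(2cd)\rfloor$. As $r\geq kd$ and $k$ is large,
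\begin{equation}\label{eq:scale}
cs+2\leq\frac rd\qquad\text{and}\qquad s\geq8L\Bigl(1+\frac{\alpha r}{kd}\Bigr)+L+2.
\end{equation}

Color $G^d$ as in Lemma~\ref{lem:coloring}. For each $s$-cluster, let $X$ be its closed neighborhood. By \eqref{eq:scale}, $X$ has diameter at most $r/d$. So $X$ lies in a ball of radius $r$ in $G$, and $\log|X|\leq r/(kd)$. Apply Lemma~\ref{lem:groups} to $X$, and give the resulting groups the color of the cluster. We regard groups coming from different clusters as different objects. They have the following properties.
\begin{enumerate}[label=(\alph*)]
\item Every group has diameter at most $r/d$.
\item Every vertex and every edge of $G^d$ is contained in a group. Indeed, it is contained in one of the sets $X$, and adjacent vertices of $X$ are in the same group by Lemma~\ref{lem:groups}(1).
\item Paths of different groups of the same color are at distance more than $L$. For groups from one cluster this is Lemma~\ref{lem:groups}(1). For groups from different clusters it follows from Lemma~\ref{lem:groups}(2) and \eqref{eq:scale}, because the clusters are more than $s$ apart.
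\end{enumerate}
Let $N$ be the intersection graph of all the groups.

\begin{claim}\label{clm:tw}
The treewidth of $N$ is bounded in terms of $H$ alone, independently of $k$.
\end{claim}
\begin{proof}
By the remark after Theorem~\ref{thm:RS}, it suffices to bound the treewidth of every subcubic subgraph $F$ of $N$ without isolated vertices. For each edge $AB$ of $F$, choose a vertex $x\in A\cap B$ and put the paths $P_{A,x}$ and $P_{B,x}$ into a family $\Pp$. Each group contributes at most three paths. By (c), we can color $\Pp$ with $3c$ colors as required in Lemma~\ref{lem:zip}. We obtain a graph $J$, a $3$-fat model of $J$ in $G^d$, and walks $W_P$.

The graph $J$ has no $H$ minor. By Theorem~\ref{thm:RS}, $\tw(\dot J)\leq\max(\tw(J),2)=\Oh_H(1)$.

For $A\in V(F)$, let $J_A\subseteq V(\dot J)$ index the sets of the model that are met by the walks $W_P$, over the paths $P$ contributed by $A$. These walks all contain $z_A$, so $J_A$ is connected in $\dot J$. If $AB\in E(F)$, then $J_A$ meets $J_B$, because the two walks for this edge share an end. Moreover, a vertex of $\dot J$ belongs to $J_A$ for at most one group $A$ of each color. Otherwise, two groups of the same color would have paths within distance $3D=L$, contrary to (c).

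Take an optimal tree decomposition of $\dot J$, and replace each bag by the set of all $A$ for which $J_A$ meets the bag. This gives a tree decomposition of $F$, so $\tw(F)+1\leq c\,(\tw(\dot J)+1)$.
\end{proof}

So we may assume that $\tw(N)<k$. Take an optimal tree decomposition of $N$, and replace each bag by the union of the groups in it. The groups containing a given vertex form a clique of $N$. Together with (b), this shows that we obtain a tree decomposition of $G$. By (a), it is $(k,r)$-coverable in $G$.

Finally, map each vertex $v$ to a group $\phi(v)$ containing it. By (a) and (b),
\[\dist_G(u,v)/r-1\ \leq\ \dist_N(\phi(u),\phi(v))\ \leq\ \dist_G(u,v)+1,\]
and every group is within distance $1$ of the image of $\phi$. Hence $G$ is $r$-quasi-isometric to $N$.
\end{proof}

Theorem~\ref{thm:main} is the case $r=kd\lceil\log n\rceil$, in which the assumption on balls holds trivially.

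\begin{proof}[Proof of Corollary~\ref{cor:EP}]
If the first outcome fails, then the disjoint union of $p$ copies of $H$ is not a $d$-fat minor. This graph is planar, so Theorem~\ref{thm:main} gives a $(k,r)$-coverable tree decomposition with $k=\Oh_{H,p}(1)$ and $r=kd\lceil\log n\rceil$. For each $d$-fat model of $H$, the vertices within distance $d$ of it form a connected set, and hence define a subtree. No $p$ of these subtrees are pairwise disjoint, so $p-1$ nodes hit them all. The vertices within distance $d$ of the corresponding bags form a $(pk,r+d)$-coverable set meeting every model.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We follow the recursive scheme of Nguyen, Scott, and Seymour~\cite{NSSweak} and of Albrechtsen and Davies~\cite{AD25}. Fix $k$ and $r$, and let
\[h\coloneqq2r+2+\lceil\log(k+1)\rceil,\qquad p\coloneqq2^h,\qquad\ell\coloneqq4r+3.\]
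A \emph{spine} is a path of length $\ell$ whose inner vertices are new. We define \emph{blocks} of level $m\geq1$. Each block $B$ has a root $o$ and two ordered sets $S(B)$, $T(B)$ of $m$ vertices. A \emph{series} is obtained from a sequence of blocks of one level by identifying all their roots, and identifying the set $T$ of each block with the set $S$ of the next, in order. We call these sets \emph{junctions}. A path \emph{crosses} a block or a series if it has a subpath inside it that joins the first junction to the last and avoids $o$.

A block of level $1$ consists of a spine, whose ends form $S$ and $T$, and an isolated root. To build a block of level $m+1$, start with a series
\[A_0,\,C_1,\,A_1,\,C_2,\,\ldots,\,C_p,\,A_p\]
of blocks of level $m$, called its \emph{sub-blocks}. Add a complete binary tree of depth $h$ with root $o$ and leaves $x_1,\ldots,x_p$ from left to right. For $1\leq i<p$, join $x_i$ by spines to all vertices of $S(C_{i+1})$, and join $x_{i+1}$ by spines to all vertices of $T(C_i)$. A leaf together with its spines to one junction is a \emph{star}, centered at that leaf. Finally, join $x_1$ and $x_p$ by spines to new vertices $s$ and $t$, respectively. Let $S$ be $S(A_0)$ followed by $s$, and let $T$ be $T(A_p)$ followed by $t$.

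Let $G$ be a block of level $k+2$. Each level multiplies the number of vertices by $\Oh(p)$, so $G$ has $2^{\Oh(k(r+\log k))}$ vertices. The blocks of any given level in $G$ form a series. A block attaches no star to its own first or last junction, so every junction has at most one star attached in all of $G$.

Call two paths \emph{far} if their distance in $G$ is at least $3$.

\begin{lemma}\label{lem:one}
No block is crossed by two far paths.
\end{lemma}
\begin{proof}
We use induction on the level, the first level being clear. For a block of higher level, form a graph $\Gamma$ by replacing each junction of the series of sub-blocks by a vertex, and replacing each sub-block, each star, and the spines to $s$ and $t$ by edges. The tree is kept.

Two far paths crossing the block yield two paths of $\Gamma-o$ from $\{s,S(A_0)\}$ to $\{t,T(A_p)\}$. They share no tree vertex, and by induction no sub-block. The four ends have degree $1$ in $\Gamma$, and the other junctions have degree at most $3$. So the two paths are \emph{compatible}: they are disjoint, and no two siblings of the tree lie on different paths.

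For a tree vertex $v$ with leaves $x_i,\ldots,x_j$ below it, let $\Gamma_v$ be the subgraph induced by the subtree of $v$ and the junctions from $S(C_i)$ to $T(C_j)$. Its \emph{left terminals} are $x_i$ and $S(C_i)$, and its \emph{right terminals} are $x_j$ and $T(C_j)$. Let $P,Q$ be compatible paths in $\Gamma_v$ starting at the two left terminals, with $Q$ ending at a right terminal. We prove by induction on the height of $v$ that
\begin{enumerate}[label=(\alph*)]
\item if $P$ ends at $v$, then it starts at $x_i$; and
\item if $P$ ends at a right terminal, then one of $P,Q$ contains $v$ and runs from $x_i$ to $x_j$.
\end{enumerate}
Statement (b) for $v=o$ gives the desired contradiction.

Both statements are clear for leaves. Let $v$ have left child $u$ and right child $u'$. Suppose first that both paths pass from $\Gamma_u$ to $\Gamma_{u'}$ before any visit to $v$. Each then contains exactly one right terminal of $\Gamma_u$ and one left terminal of $\Gamma_{u'}$, so neither returns to $\Gamma_u$. By (b) for $u$, one of them contains $u$ and leaves $\Gamma_u$ at a leaf. This path enters $\Gamma_{u'}$ at a junction. By (a) or (b) for $u'$, it is the other path that contains $u'$. This contradicts compatibility.

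So one of the paths stays in $\Gamma_u$ until it steps from $u$ to $v$. In case (a) this path is $P$, and we apply (a) for $u$, cutting $Q$ at its first right terminal of $\Gamma_u$. In case (b), apply (a) and its mirror image to the two parts into which $v$ splits this path.
\end{proof}

\begin{lemma}\label{lem:nogrid}
The $64\times64$ grid is not a $3$-fat minor of $G$.
\end{lemma}
\begin{proof}
Otherwise there is a $3$-fat model of the $31\times31$ grid avoiding $o$. The set of each inner vertex of this grid meets four disjoint connected sets that leave it, so it contains a vertex of degree at least $3$ in $G$. Choose one such vertex in each, and call the resulting $841$ vertices \emph{pins}. No pin is an inner vertex of a spine.

After deleting seven vertices from the grid, all vertices in untouched rows and columns lie in one component, which misses at most $49$ vertices of the grid. By Menger's theorem and fatness, we get:
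\begin{itemize}
\item[$(\dagger)$] Any two disjoint sets of at least $50$ pins each are joined by eight pairwise far paths in $G-o$.
\end{itemize}

Let $B$ be a block of least level containing at least $50$ pins. This level is at least $2$. Let $B^+$ be the union of $B$ and its at most two neighbors in the series of its level. A path of $G-o$ from $B$ to a pin outside $B^+$ crosses one of these neighbors or contains the center of one of at most four stars. By Lemma~\ref{lem:one}, there are at most six pairwise far paths of this kind. So by $(\dagger)$, at most $49$ pins lie outside $B^+$.

Hence some block $B'$ of the same level has at least $264$ pins, while each of its sub-blocks has at most $49$. For a vertex $v\neq o$ of the tree of $B'$, with leaves $x_i,\ldots,x_j$, let $G_v$ be the union of the subtree of $v$ and the sub-blocks from $C_i$ to $C_j$. For some child $v$ of $o$, the set $G_v$ has more than $50$ pins, as otherwise $B'$ would have at most $2\cdot50+3\cdot49+2<264$ pins. Choose a lowest $v$ for which $G_v$ has more than $50$ pins. It is not a leaf, so $G_v$ has at most $2\cdot50+49+1=150$ pins.

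Thus more than $50$ pins lie outside $G_v\cup A_{i-1}\cup A_j$. A path of $G-o$ from $G_v$ to such a pin crosses $A_{i-1}$ or $A_j$, or contains one of $v,x_{i-1},x_i,x_j,x_{j+1}$ (those that exist). By Lemma~\ref{lem:one}, there are at most seven pairwise far paths of this kind, contrary to $(\dagger)$.
\end{proof}

Let $O$ be the ball of radius $2r$ around $o$.

\begin{lemma}\label{lem:lanes}
Given at most $m-1$ balls of radius $r$ in $G$, every series of blocks of level $m$ in $G$ is crossed by a path avoiding these balls and $O$.
\end{lemma}
\begin{proof}
Balls containing $o$ lie in $O$, so we may discard them. The case $m=1$ is clear. Consider a series of level $m+1$ and at most $m$ balls. All its sub-blocks together form a series of level $m$. If at most $m-1$ of the balls meet it, we are done by induction.

So suppose all the balls meet it. As $\ell>2r$, they miss the trees added at level $m+1$ and the spines to the vertices $s$ and $t$ of that level. If one of them meets a spine of a star of that level, it contains the junction end of this spine. It suffices to connect $x_1$ to $x_p$ in each block of the series.

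Deleting $O$ splits the tree of the block into subtrees with at least two leaves each. Let $x_i$ and $x_{i+1}$ lie in different subtrees. No ball meets both $C_i$ and $C_{i+1}$, so one of them is met by at most $\lfloor m/2\rfloor\leq m-1$ balls. By induction, it is crossed by a path avoiding all the balls and $O$. Extended by two spines, this path joins $x_{i-1}$ to $x_{i+1}$, or $x_i$ to $x_{i+2}$. In either case it connects the two subtrees.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemma~\ref{lem:nogrid}, it remains to rule out a $(k,r)$-coverable tree decomposition. Consider all sets $P\cup Z$, where $Z$ is a star added at the last level and $P$ is a path crossing the series of sub-blocks of $G$. Each such path meets every junction of the series, and hence each such star. So these sets are connected and pairwise intersecting. Therefore every tree decomposition has a bag meeting all of them.

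Now take any $k$ balls of radius $r$. By Lemma~\ref{lem:lanes} with $m=k+1$, some path $P$ avoids them. The last tree has at least $k+1$ subtrees of height $r+1$. Choose one star centered at the first leaf of each. These stars are pairwise more than $2r$ apart, so one of them avoids the balls as well. Hence the bag is not $(k,r)$-coverable.
\end{proof}

\section{Proofs of Theorems~\ref{thm:doubling} and~\ref{thm:thin}}\label{sec:side}

In a doubling graph, the whole metric is carried by a family of paths to which Lemma~\ref{lem:zip} applies.

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
Let $G$ be $\kappa$-doubling. We work in $G^d$, which is also $\kappa$-doubling. Let $D$ be the constant of Lemma~\ref{lem:zip} for $\kappa^8$ colors, and put $L\coloneqq4D$. Let $Y$ be a maximal set of vertices at pairwise distance more than $L$. For each pair of possibly equal vertices of $Y$ at distance at most $2L+1$, put a shortest path between them into $\Pp$. Shortest paths are $L$-taut.

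A ball of radius $8L$ is covered by $\kappa^4$ balls of radius $L/2$, so it contains at most $\kappa^4$ vertices of $Y$. Every member of $\Pp$ within distance $L$ of a given $P\in\Pp$ has both ends within distance $8L$ of a fixed end of $P$. There are at most $\kappa^8$ such members, including $P$ itself. Thus a greedy coloring meets the requirements of Lemma~\ref{lem:zip}, and we obtain a graph $J$ with a $3$-fat model in $G^d$ whose union contains $Y$.

For each vertex $v$, choose $y_v\in Y$ within distance $L$ of $v$. Let $\phi(v)$ be a vertex of $J$ such that $y_v$ lies in its set or in the set of an incident edge. If $u$ and $v$ are adjacent, then $y_u$ and $y_v$ are joined by a walk of length at most $D(2L+1)$ in the model, so
\[\dist_J(\phi(u),\phi(v))\leq D'\coloneqq D(2L+1)+2.\]
Let $J'$ be the subgraph of $J$ induced by the vertices within distance $D'$ of the image of $\phi$. The last inequality remains true in $J'$. Conversely, the sets of the model have diameter at most $D$, so for all $u,v$,
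\[\dist_{G^d}(u,v)\leq2D\cdot\dist_{J'}(\phi(u),\phi(v))+3D+2L.\]
Hence $G^d$ is $\Oh_\kappa(1)$-quasi-isometric to $J'$, and $G$ is $\Oh_\kappa(d)$-quasi-isometric to $J'$. By Theorem~\ref{thm:power}, $J'$ is a $d$-fat minor of $G$.
\end{proof}

For Theorem~\ref{thm:thin} we use the random shifts of Miller, Peng, and Xu~\cite{MPX13}. The next lemma is a standard consequence of their method.

\begin{lemma}\label{lem:shifts}
Let $G$ have $n$ vertices, let $c\coloneqq\lceil3\ln(4n)\rceil$, and let $s\geq1$. There is a family of connected sets of diameter $\Oh(s\log n)$, colored with $c$ colors, such that distinct sets of the same color are more than $2s$ apart, and the closed neighborhood of each vertex lies in one of the sets.
\end{lemma}
\begin{proof}
We may treat each component separately. For each color, give every vertex $u$ an independent exponential random variable $\xi_u$ with mean $2s+2$. Put $f_u(v)\coloneqq\xi_u-\dist_G(u,v)$, and take the nonempty sets among
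\[K_u\coloneqq\{v\colon f_u(v)>f_{u'}(v)+2s\text{ for all }u'\neq u\}.\]
A step towards $u$ does not decrease $f_u-f_{u'}$, so $K_u$ is connected. Any step changes $f_u-f_{u'}$ by at most $2$, so distinct sets are more than $2s$ apart. For $v\in K_u$ we have $f_u(v)\geq f_v(v)\geq0$, so $\dist_G(u,v)\leq\xi_u$.

Fix $v$. Since the exponential distribution is memoryless, with probability at least $1/e$ the largest value $f_u(v)$ exceeds all the others by more than $2s+2$. In that case $K_u$ contains the closed neighborhood of $v$. With probability at least $1-n(1-1/e)^c\geq3/4$, this happens for every $v$ in some color. With probability at least $3/4$, all the variables are at most $(2s+2)\ln(4cn)$. So both events can occur together.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Apply Lemma~\ref{lem:shifts} with $s\coloneqq2cd$. We enlarge the sets in increasing order of color. While the current set $K$ is disjoint from, but at distance less than $d$ from, an enlarged set of smaller color, add to $K$ a shortest path to that set.

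We claim that each enlarged set lies within distance $cd$ of the original one. Assume this for the smaller colors. Then distinct enlarged sets of one such color are more than $2cd$ apart. Each path added to $K$ starts in the original set or on an earlier added path, and ends in a set that $K$ did not meet before. A chain of $c$ added paths, each starting on the previous one, would reach two distinct sets of the same color within distance $cd$ of each other. So there is no such chain, and the claim follows.

In the end, the sets are connected, have diameter $\Oh(d\log^2n)$, and any two of them either intersect or are at distance at least $d$. Let $G'$ be their intersection graph. Every vertex and edge of $G$ lies in one of the sets. So, as at the end of the proof of Theorem~\ref{thm:growth}, $G$ is $\Oh(d\log^2n)$-quasi-isometric to $G'$. Given a $2$-fat model in $G'$, replace each of its members by the union of the corresponding sets. The result is a $d$-fat model of the same graph in $G$.
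\end{proof}

\section{Conjectures}\label{sec:conj}

Theorem~\ref{thm:main} falls short of a logarithmic version of the full fat minor conjecture in two respects. It requires $H$ to be planar, and the graph of bounded treewidth that it produces may contain $H$ as a minor. We expect that neither restriction is necessary.

\begin{conjecture}\label{conj:log}
For every graph $H$, every $n$-vertex graph with no $d$-fat $H$ minor is $\Oh_H(d\log n)$-quasi-isometric to a graph with no $H$ minor.
\end{conjecture}

By Theorem~\ref{thm:thin}, proving this with polylogarithmic distortion reduces to the case $d=2$. The proof of Theorem~\ref{thm:doubling} does not extend directly. If long paths are attached to every vertex of a long path, then the number of colors needed in Lemma~\ref{lem:zip} grows with $L$.

Theorems~\ref{thm:main} and~\ref{thm:lower} determine the order of the radius when the number of balls is constant. At the other extreme, Theorem~\ref{thm:lower} shows that constant radius can require $\Omega(\log n/\log\log n)$ balls. We believe this is close to the truth.

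\begin{conjecture}\label{conj:balls}
For every planar graph $H$, every $n$-vertex graph with no $d$-fat $H$ minor has an $(\Oh_H(\log n),\Oh_H(d))$-coverable tree decomposition.
\end{conjecture}

This would imply that graphs of bounded degree with no fat grid have logarithmic treewidth.

\end{document}
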